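\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gE}{\mathfrak{E}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rel}{\mathrm{int}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\tr}{Tr}
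\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\dv}{div}

\title[Corrections to the molecular limit]{Corrections to the Molecular Limit
of Quantum Coulomb Gases from an Upper-Symbol Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider electrons and nuclei with Coulomb interaction in the Saha regime,
where the inverse temperature $\beta$ tends to infinity and the chemical
potentials converge. The pressure is known to equal that of an ideal gas of the
most favourable atoms, ions and molecules, up to a relative error
$e^{-\eta\beta}$ with some small $\eta>0$. We determine every correction that is
exponentially larger than the square of the density. These corrections are the
ideal pressures of the other bound states and one Debye--H\"uckel term, to which
all ions contribute. The proof compares the quantum gas with classical gases of
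clusters, using an upper-symbol representation of the ideal mixture in one
direction and the Golden--Thompson inequality in the other.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Saha's description \cite{Saha}, a cold and dilute gas of electrons and nuclei
is an ideal mixture of chemical species, with pressure given by
\[
  \beta P\approx\sum_c\rho_c,\qquad
  \rho_c=\Big(\frac{M_c}{2\pi\beta}\Big)^{3/2}e^{-\beta(E_c-\mu\cdot N_c)} .
\]
Here $c$ is a bound state with mass $M_c$, energy $E_c$ and composition $N_c$.
The many-body Hamiltonian contains no such species, and the sum diverges if all
bound states are included. The formula is therefore an asymptotic statement. It
concerns the \emph{molecular limit}, in which $\beta\to\infty$ and $\mu$ stays in
the region where the vacuum is stable.

The leading term in this limit was derived by Fefferman \cite{Fef} for hydrogen
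and by Conlon, Lieb and Yau \cite{CLY89} for general nuclei. Macris and Martin
\cite{MM} treated ionization equilibrium, and Graf and Schenker \cite{GS} gave a
shorter proof. These results identify the dominant species, with a relative error
that is at best $e^{-\eta\beta}$ for an unspecified small $\eta>0$. The review
of Brydges and Martin \cite[Section~I.A]{BM} lists the lowest order corrections
to the molecular limit among its open problems. For hydrogen, Alastuey,
Ballenegger, Cornu and Martin \cite{ABCM} computed these corrections by a formal
diagrammatic expansion. We know of no rigorous derivation of any of them.

In this paper, we prove that for every $\eta>0$
\begin{equation}\label{eq:intro}
  \beta P=\sum_c\rho_c+\frac{\kappa^3}{12\pi}+O(\rho^{2-\eta}),
  \qquad \kappa^2=4\pi\beta\sum_cq_c^2\rho_c .
\end{equation}
Here $\rho$ is the density of the dominant species, $q_c$ is the charge of $c$,
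and the sums run over the finitely many bound states whose density is not
absorbed in the error. The precise statement is Theorem~\ref{thm:main}. It allows
any finite set of nuclei, with arbitrary masses, charges and statistics.

The term $\kappa^3/12\pi$ is that of Debye--H\"uckel theory. For classical
plasmas this theory was justified by Brydges and Federbush \cite{BF}, Imbrie
\cite{Imb} and Kennedy \cite{Ken}. Fontaine \cite{Fon} obtained it in a combined
classical and mean-field limit of charge-symmetric quantum systems with Boltzmann
statistics. None of these models contains quantum binding, which in
\eqref{eq:intro} may be present at leading order.

\subsection{Motivation and the upper-symbol formulation}

The earlier proofs divide space into cells that are mostly empty. Cutting the
Coulomb interaction on a scale $\ell\lesssim\rho^{-1/3}$ costs about $1/\ell$ per
particle. In an ionized gas this exceeds the Debye--H\"uckel energy, which is of
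order $\rho^{1/2}$ per particle. We need a comparison with classical mechanics
that costs nothing for an isolated atom or ion.

We take this comparison from the work of Liang \cite{Liang} on the
classical-field limit of Bose gases; see also \cite{Liang2}. There the free Gibbs
state is written exactly as a mixture of coherent states. Trial states are
obtained by changing the mixing measure, and their entropy is controlled by the
monotonicity of the relative entropy. The Golden--Thompson inequality gives the
opposite bound. Both steps are exact for the free gas.

We apply this idea to the ideal mixture of atoms, ions and molecules. Coherent
states are replaced by the Gaussian wave packets of Feynman and Hibbs \cite{FH}:
\begin{equation}\label{eq:packets}
  e^{\beta\Delta/2M}=\Big(\frac{M}{2\pi\beta}\Big)^{3/2}
  \int_{\R^3}\proj{g^0(\cdot-x)}\dd x ,
\end{equation}
where $g^0$ is a normalized Gaussian of width $\sqrt{\beta/M}$. The second
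quantization of \eqref{eq:packets} is an upper-symbol representation for either
statistics. Its symbol is a classical point process.

\subsection{Organization of the paper}

Section~\ref{sec:setting} contains the model and the results, and
Section~\ref{sec:strategy} describes the proof. Section~\ref{sec:classical}
treats two classical gases. Section~\ref{sec:quantum} decomposes the quantum gas
into clusters. The two bounds on the pressure are proved in
Section~\ref{sec:pressure}. A stability estimate is deferred to
Appendix~\ref{app:stability}.

\section{Setting and main results}\label{sec:setting}

\subsection{Many-body framework}

There are $S$ species of particles, each spin state being counted as a species.
Two of them are the spin states of the electron, which is a fermion of charge
$-1$. The others are nuclei, with charges $e_s>0$ and either statistics. The
masses $m_s$ are positive. For $N\in\mathbb N_0^S$ let $|N|=\sum_sN_s$ and
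\[
  H_N=K+W[|x|^{-1}],\qquad K=\sum_{i=1}^{|N|}\frac{-\Delta_i}{2m_i},\qquad
  W[u]=\sum_{i<j}e_ie_j\,u(x_i-x_j).
\]
All wave functions are symmetric or antisymmetric within each species, according
to its statistics. Let $E(N)$ be the bottom of the spectrum of $H_N$ on
$\R^{3|N|}$. With Dirichlet conditions on $\Lambda=(0,L)^3$, set
\[
  \Xi_\Lambda=\sum_N\tr e^{-\beta(H_{N,\Lambda}-\mu\cdot N)},\qquad
  \beta P(\beta,\mu)=\lim_{L\to\infty}L^{-3}\log\Xi_\Lambda .
\]
By Lieb and Lebowitz \cite{LL}, the limit exists and is unchanged if $\mu$ is
shifted along the vector of charges $e=(e_s)$.

\subsection{Complexes and the ideal mixture}

The molecular limit is taken in the stability region
\[
  \cR=\big\{\mu\in\R^S:\ \inf_{N\ne0}\,(E(N)-\mu\cdot N)/|N|>0\big\}.
\]
It contains all sufficiently negative $\mu$, by the stability of matter
\cite{DL}. For $\mu^*\in\cR$ let
\[
  \eps_*=\min_{N\neq0}\big(E(N)-\mu^*\cdot N\big)>0 .
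\]
The dominant species have density $e^{-\beta\eps_*+o(\beta)}$.

Let $H_N^{\rel}$ be $H_N$ with the centre of mass removed. By the HVZ theorem,
the essential spectrum of $H_N^{\rel}-\mu^*\cdot N$ lies in $[2\eps_*,\infty)$.
The eigenfunctions below $2\eps_*$ decay exponentially, and so do their
gradients in the $L^2$ sense; see \cite[Sections~XIII.5 and XIII.11]{RS}.

Fix $\eps\in(\eps_*,2\eps_*)$. For each $N\ne0$, choose an orthonormal eigenbasis
of the spectral subspace $\{H_N^{\rel}-\mu^*\cdot N\le\eps\}$. The union of these
bases is a finite set $\cC$, whose elements we call \emph{complexes}. A complex
$c$ has a composition $N_c$, an energy $E_c$, a mass $M_c$ and a charge $q_c$. It
is an \emph{ion} if $q_c\ne0$. For a single particle, $E_c=0$. We set
\[
  \rho_c=\Big(\frac{M_c}{2\pi\beta}\Big)^{3/2}e^{-\beta(E_c-\mu\cdot N_c)},
  \qquad \kappa^2=4\pi\beta\sum_{c\in\cC}q_c^2\rho_c .
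\]

\subsection{Main results}

\begin{assumption}\label{ass}
As $\beta\to\infty$, the chemical potentials $\mu=\mu(\beta)$ converge to
$\mu^*\in\cR$, and the ideal mixture is neutral in the sense that
$\sum_{c\in\cC}q_c\rho_c=O(e^{-\beta\eps})$.
\end{assumption}

\begin{theorem}[Corrections to the molecular limit]\label{thm:main}
Let $\eps\in(\eps_*,2\eps_*)$ and let Assumption~\ref{ass} hold. Then, as
$\beta\to\infty$,
\begin{equation}\label{eq:main}
  \beta P(\beta,\mu)=\sum_{c\in\cC}\rho_c+\frac{\kappa^3}{12\pi}
  +O(e^{-\beta\eps}).
\end{equation}
\end{theorem}

\begin{remark}[Neutrality]\label{rem:neutral}
The neutrality condition is the usual way of fixing the shift of $\mu$ along $e$;
compare \cite[Section~I.D]{BM}. It is void if $\cC$ contains no ion. Suppose
instead that the least value of $E_c-\mu^*\cdot N_c$ is the same for positive and
for negative ions. Then, for any $\mu(\beta)\to\mu^*$, the increasing function
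$\nu\mapsto\sum_cq_c\rho_ce^{\beta\nu q_c}$ has a zero $\nu(\beta)\to0$. The
theorem applies to $\mu+\nu e$, which has the same pressure as $\mu$.
\end{remark}

\begin{remark}[Scope]
Theorem~\ref{thm:main} gives the lowest order correction whenever that correction
is exponentially larger than $e^{-2\beta\eps_*}$. At the order
$e^{-2\beta\eps_*}$ one expects the second virial coefficients of the dominant
species to enter, including van der Waals forces. We do not compute these terms,
and we do not study correlations.
\end{remark}

Consider now electrons and protons, and let $E_H<0$ be the ground-state energy of
the hydrogen atom. Whether ionization equilibrium occurs inside $\cR$ is a
question about the constant in the stability of matter. As in \cite{Fef,MM}, we
use the hypothesis that, for some $B<|E_H|$,
\begin{equation}\label{eq:F}
  E(N)\ge-B(|N|-1)\quad\text{for all $N\ne0$ except one electron with one proton.}
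\end{equation}
This is expected to hold but has not been proved. Theorem~\ref{thm:main} does not
depend on it.

\begin{corollary}[Hydrogen plasma]\label{cor:H}
Assume \eqref{eq:F} and let $\bar\mu=(\mu_e+\mu_p)/2\to E_H$. Then \eqref{eq:main}
holds for every $\eps\in(|E_H|,2|E_H|)$, with $\mu_e^*=\mu_p^*=E_H$ and with
$\mu_p-\mu_e$ fixed by neutrality. If moreover $E(N)>(|N|-\frac32)E_H$ for all
$|N|\ge3$, then for some $\eta>0$
\[
  \beta P=2\rho_0+\rho_H+\frac{(8\pi\beta\rho_0)^{3/2}}{12\pi}
  \big(1+O(e^{-\eta\beta})\big),
\]
where
\[
  \rho_0=2\Big(\frac{\sqrt{m_em_p}}{2\pi\beta}\Big)^{3/2}e^{\beta\bar\mu},\qquad
  \rho_H=4\Big(\frac{m_e+m_p}{2\pi\beta}\Big)^{3/2}e^{\beta(2\bar\mu-E_H)} .
\]
\end{corollary}

Relative to Saha's pressure $2\rho_0+\rho_H$, the corrections in \eqref{eq:main}
decay like $e^{-\beta\Delta}$. With tabulated binding energies, $\Delta$ is about
$6.8$\,eV for the Debye--H\"uckel term, $9.1$\,eV for $\mathrm H_2$, $10.2$\,eV
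for the first excited atomic level, and $11.0$\,eV for $\mathrm H_2^+$. These are
the rates of the first four corrections predicted in \cite{ABCM}. The error in
\eqref{eq:main} can be given any rate below $|E_H|\approx13.6$\,eV.

\section{Strategy of the proof}\label{sec:strategy}

\noindent\textbf{Pressure lower bound.}
We attach a wave packet of a complex to each point of a classical hard-sphere
configuration. The energy of the resulting state is classical by Newton's theorem.
Its entropy is bounded by comparison with the upper symbol of the ideal mixture,
following \cite{Liang}. This reduces the problem to a classical plasma whose
activities differ from $\rho_c$ by a factor $1+O(e^{-\beta^2})$.

\medskip
\noindent\textbf{Pressure upper bound.}
We split each configuration into clusters by a partition of unity that is
constant near an isolated, tightly bound complex. The Golden--Thompson inequality
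then gives a classical gas of clusters. For classical particles with short-range
forces, a related ideal-mixture bound appears in \cite{JK}.

\medskip
\noindent\textbf{The classical gases.}
Both classical estimates must be accurate to almost the square of the density,
without charge symmetry. For the upper bound we iterate the complex shift of
McBryan and Spencer \cite{MS}, which was used for plasmas in \cite{Fon}. For the
lower bound we create the particles one after another, at a rate that makes the
screened potential a martingale. This is a choice of control in the variational
formula for Poisson processes \cite{BDM}, in the spirit of \cite{BG}.

\medskip
\noindent\textbf{Conventions.}
Fix $\eps_1\in(\eps/2,\eps_*)$ and put
\[
  z=e^{-\beta\eps_1},\qquad \ell=e^{\delta\beta}.
\]
Constants $C$, including exponents, do not depend on $\beta$, $L$ or $\delta$. We
choose $\delta>0$ small at the end and then take $\beta$ large. For each of the
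finitely many constants that occur, we therefore have $\beta^C\le\ell$,
$z\ell^C\to0$ and $z^2\ell^C\le e^{-\beta\eps}$.

Let $\gE$ be the real Hilbert space of charge distributions with
\[
  \langle f,g\rangle=\beta\iint\frac{f(x)g(y)}{|x-y|}\dd x\dd y .
\]
Fix a smooth radial probability density $\sigma$ supported in the unit ball, and
let $f_x=\ell^{-3}\sigma((\cdot-x)/\ell)$. Then
$\langle f_x,f_y\rangle=\beta v(x-y)$, where $0\le v(x)\le C/(\ell+|x|)$ and
$v(x)=1/|x|$ for $|x|\ge2\ell$. For a vector field $F$ we have
\begin{equation}\label{eq:div}
  \|\dv F\|^2\le4\pi\beta\|F\|_{L^2}^2 .
\end{equation}

A \emph{cluster} $\omega$ is a finite configuration of particles. It has a centre
of mass $X_\omega$, a charge $q_\omega$, and a smeared charge distribution
$f_\omega=\sum_ie_if_{x_i}$. It is \emph{small} if it has at most $n_0$ particles
and \emph{large} otherwise. The constant $n_0$ is fixed in
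Section~\ref{sec:quantum}. Small clusters will always have diameter at most
$8n_0\ell$.

We write $\cH$ for the classical and the quantum relative entropy.

\section{Classical model: Debye--H\"uckel bounds}\label{sec:classical}

\subsection{Upper bound for a gas of clusters}

Let $\lambda=\1_\Lambda(X)\dd X\otimes\lambda'$ be a measure on small clusters,
where $\lambda'$ is a measure on compositions and internal coordinates. Set
\[
  z_\lambda=\int\dd\lambda',\qquad
  \kappa_\lambda^2=4\pi\beta\int q_\omega^2\dd\lambda' .
\]
Let $\phi$ be the centred Gaussian field with
$\E\,\phi(f)\phi(g)=\langle f,g\rangle$, and define
\[
  c_\omega=e^{\|f_\omega\|^2/2}\cos\phi(f_\omega).
\]
Since $\|f_\omega\|^2\le C\beta/\ell$, we have $|c_\omega|\le2$.

\begin{proposition}\label{prop:upper}
If $z_\lambda\le z$ and $\kappa_\lambda\ge e^{-C\beta}$, then
\[
  \log\E\exp\int c_\omega\dd\lambda\le
  L^3\Big(z_\lambda+\frac{\kappa_\lambda^3}{12\pi}+Cz^2\ell^2\Big).
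\]
\end{proposition}

\begin{proof}
Let $\E_t$ be the expectation with weight proportional to
$\exp(t\int c_\omega\dd\lambda)$. The left side equals
$\int_0^1\int\E_tc_\omega\dd\lambda\dd t$. Fix $t>0$, $\omega$ and $h\in\gE$.
In $\E_te^{\ii\phi(f_\omega)}$ make the shift
$\phi(f)\to\phi(f)+\ii\langle h,f\rangle$, which is a contour shift in the single
variable $\phi(h)$. Taking absolute values and using
$\operatorname{Re}\cos(a+\ii b)=\cos a\cosh b$, we get
\begin{equation}\label{eq:MS}
  \E_tc_\omega\le e^{\|f_\omega-h\|^2/2}\,\E_te^{Z},\qquad
  Z=t\int c_{\omega'}\big(\cosh\langle h,f_{\omega'}\rangle-1\big)
  \dd\lambda(\omega').
\end{equation}

Let $m=\sqrt t\,\kappa_\lambda$ and choose
\[
  h=f_\omega-q_\omega\frac{m^2e^{-m|x-X_\omega|}}{4\pi|x-X_\omega|}.
\]
Then $\|f_\omega-h\|^2=\beta q_\omega^2m/2$. The subtracted cloud has potential
$q_\omega(1-e^{-m|x-X_\omega|})/|x-X_\omega|$. Both $f_\omega$ and $f_{\omega'}$
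are supported within $C\ell$ of their centres, and $m\le1/\ell$. Hence, with
$r=|X_\omega-X_{\omega'}|$,
\[
  |\langle h,f_{\omega'}\rangle|\le
  \beta|q_\omega q_{\omega'}|\frac{e^{-mr}}{\ell+r}
  +\frac{C\beta\ell}{(\ell+r)^2}.
\]
We use $\cosh y-1\le y^2/2+y^4$ for small $y$, and
$\int_{\R^3}e^{-2mr}r^{-2}=2\pi/m$. This gives
\begin{align*}
  w&:=t\int\big(\cosh\langle h,f_{\omega'}\rangle-1\big)\dd\lambda(\omega')\\
  &\le\tfrac14\beta q_\omega^2m+Cz\beta^4\ell\,t(1+|\log m|)
  \le\tfrac14\beta q_\omega^2m+z\ell^2 .
\end{align*}

Since $|Z|\le2w$, a first use of \eqref{eq:MS} gives
$\E_tc_\omega\le1+C(\beta\kappa_\lambda+z\ell^2)$ for every $\omega$. Insert this
into the definition of $Z$. As $(\beta\kappa_\lambda)^2\le Cz\beta^3$, we obtain
$\E_tZ\le w+z\ell$, and then $\E_te^Z\le1+w+Cz\ell$. A second use of
\eqref{eq:MS} yields
\[
  \E_tc_\omega\le1+\tfrac12\beta q_\omega^2\kappa_\lambda\sqrt t+Cz\ell^2 .
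\]
Integration over $\omega$ and $t$ proves the claim.
\end{proof}

\subsection{Lower bound for charged hard spheres}

Given activities $z_c\ge0$, $c\in\cC$, define
\[
  \Xi^{\cl}_\Lambda=\sum_{n\ge0}\frac1{n!}\sum_{c_1,\dots,c_n}
  \prod_iz_{c_i}\int_{\Lambda^n}\prod_{i<j}\1_{|x_i-x_j|\ge2\ell}\;
  e^{-\cW}\dd\bx,\qquad
  \cW=\beta\sum_{i<j}\frac{q_{c_i}q_{c_j}}{|x_i-x_j|}.
\]
In this subsection only, $\chi=\sum_cq_c^2z_c$, $\chi_3=\sum_cq_c^3z_c$ and
$\kappa^2=4\pi\beta\chi$.

\begin{proposition}\label{prop:lower}
If $\sum_cz_c\le z$ and $\sum_cq_cz_c=0$, then
\[
  \liminf_{L\to\infty}L^{-3}\log\Xi_\Lambda^{\cl}\ge
  \sum_cz_c+\frac{\kappa^3}{12\pi}-z^2\ell^C .
\]
\end{proposition}

\begin{proof}
If $\chi\le z^2$, we set the activities of all ions to zero. This lowers
$\Xi^{\cl}_\Lambda$ and changes the claimed bound by $O(z^2)$. So we may assume
that $\chi=0$ or $\chi>z^2$. In the second case there are ions of both signs with
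activity at least $z^2/C$. In the first case all charges below vanish, and only
the hard cores have to be treated.

Let $R=z^{-2}$ and $r=\ell^2$. Let $\Omega\subset\Omega^+$ be concentric cubes of
sides $R$ and $R+4r$. Let $\Pi$ be the Poisson law on $\Omega^+\times\cC$ with
intensities $z_c$. We call a quantity \emph{negligible} if it is
$O(R^Ce^{-\sqrt\ell})$. We construct a trial law in $\Omega^+$ and then repeat it
independently.

\smallskip
\noindent\emph{Step 1: the screened kernel.}
For $0\le s\le1$ define
\[
  T=\chi\int_\Omega\proj{f_y}\dd y\quad\text{on }\gE,\qquad
  Y_s(x,y)=\langle f_x,(1+sT)^{-1}f_y\rangle .
\]
Then $Y_0=\beta v$ and
\begin{equation}\label{eq:dY}
  \partial_sY_s(x,x')=-\chi\int_\Omega Y_s(x,y)Y_s(y,x')\dd y .
\end{equation}
The operator $T$ is bounded above by the Fourier multiplier $\kappa^2/p^2$. Hence
the positive definite kernel $Y_0-Y_s$ has diagonal at most
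\[
  \beta\int\frac{4\pi}{p^2}\frac{\kappa^2}{p^2+\kappa^2}\frac{\dd p}{(2\pi)^3}
  =\beta\kappa .
\]
It follows that $|Y_s|\le\beta v+\beta\kappa\le C\beta/\ell$, and that for all $x$
\begin{equation}\label{eq:Y23}
  \chi\int_0^1\!\!\int_\Omega Y_s(x,y)^2\dd y\dd s\le\beta\kappa,\qquad
  \chi\int_0^1\!\!\int_\Omega|Y_s(x,y)|^3\dd y\dd s\le z\ell .
\end{equation}
The first bound comes from \eqref{eq:dY}. For the second, use
$|Y_s|\le C\beta/(\ell+|x-y|)$ when $|x-y|\le1/\kappa$. When $|x-y|>1/\kappa$,
use $|Y_s|\le C\beta\kappa$ and the first bound.

\smallskip
\noindent\emph{Step 2: a birth process without hard cores.}
Starting from the empty configuration, we create \emph{virtual} particles during
the time interval $[0,1]$. If those present at time $t$ have positions $x_i$ and
charges $q_i$, put
\[
  \Phi_t(x)=\sum_iq_iY_{1-t}(x,x_i).
\]
A particle of type $c$ is born at $x\in\Omega$ with intensity $z_cu_c$, where
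$u_c=1-q_c\Phi_{t-}(x)$. We stop the process, and say that it \emph{fails}, as
soon as one of the following occurs:
\begin{itemize}
\item[(i)] $\max_c|q_c|\,\sup_{\Omega^+}|\Phi_t|\ge1/2$;
\item[(ii)] some ball of radius $4r$ contains at least $\ell$ virtual particles.
\end{itemize}
Let $\tau$ be the time of failure, with $\tau=1$ if there is none. After $\tau$
we freeze $\Phi$. We set $u_c=0$ after $\tau$ and outside $\Omega$. Since
$u_c\le3/2$, the virtual particles are dominated by a Poisson process of
intensity $3z/2$. By (ii), their number never exceeds $CR^3$.

By neutrality, charge is created at the mean rate $-\chi\Phi_t(y)\dd y$. By
\eqref{eq:dY}, between births
$\partial_t\Phi_t(x)=\chi\int_\Omega Y_{1-t}(x,y)\Phi_t(y)\dd y$. The two drifts
cancel, so $\Phi_t(x)$ is a martingale for each $x$. Its jumps are at most
$C\beta/\ell$. Its predictable quadratic variation is
\begin{equation}\label{eq:bracket}
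  \int_0^{t\wedge\tau}\!\!\int_\Omega Y_{1-s}(x,y)^2
  \big(\chi-\chi_3\Phi_s(y)\big)\dd y\dd s\le2\beta\kappa .
\end{equation}

Freedman's inequality \cite{Fre} shows that $\sup_t|\Phi_t(x)|$ exceeds any fixed
positive constant with probability at most $2e^{-\ell/(C\beta)}$. The Lipschitz
constant of $\Phi_t$ is at most $CR^3$, so (i) is controlled by a union bound over
$R^C$ points. By the Poisson domination, (ii) has probability at most
$CR^3(Czr^3)^{\ell-1}$. Thus failure has probability at most $e^{-\sqrt\ell}$.
In the expectations below, the restriction to $t<\tau$ can therefore be inserted
or removed at negligible cost.

We claim that
\begin{equation}\label{eq:moments}
  \E\Phi_t(x)=0,\qquad \E\Phi_t(x)^2\le2\beta\kappa,\qquad
  |\E\Phi_t(x)^3|+\E\Phi_t(x)^4\le Cz\ell .
\end{equation}
The fourth moment is bounded by Rosenthal's inequality, \eqref{eq:Y23} and
\eqref{eq:bracket}. By It\^o's formula, the third moment is the expected sum of
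the cubes of the jumps plus $3\E\int\Phi_s(x)\dd\langle\Phi(x)\rangle_s$. The
first term is at most $Cz\ell$ by \eqref{eq:Y23}. In the second, insert
\eqref{eq:bracket}. The part containing $\chi$ is negligible because
$\E\Phi_s(x)=0$. The part containing $\chi_3$ is at most $C(\beta\kappa)^2$,
because $|\chi_3|\le C\chi$. This proves \eqref{eq:moments}.

\smallskip
\noindent\emph{Step 3: energy and entropy.}
Let $V_t=\sum_{i<j}q_iq_jY_{1-t}(x_i,x_j)$ and $y_s(x)=-\partial_sY_s(x,x)$.
Between births,
\[
  \partial_tV_t=\frac\chi2\int_\Omega\Phi_t^2-\frac12\sum_iq_i^2y_{1-t}(x_i).
\]
Births increase $V_t$ at the mean rate $-\chi\int_\Omega\Phi_t^2$. Since
$\E\Phi=0$, the mean of the measure $\sum_iq_i^2\delta_{x_i}$ at time $t$ is
$t\chi\1_\Omega$, up to a negligible error. Moreover,
\[
  \chi\int_\Omega\int_0^1(1-s)y_s(x)\dd s\dd x
  =\int_0^1\tr\Big(T-\frac{T}{1+sT}\Big)\dd s=\tr\big(T-\log(1+T)\big).
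\]
Consequently, up to a negligible error,
\[
  \E V_\tau=-\frac\chi2\E\int_0^\tau\!\!\int_\Omega\Phi_t^2
  -\frac12\tr\big(T-\log(1+T)\big).
\]
Let $\ent(u)=u\log u-u+1$. For $|y|\le1/2$ we have
$\ent(1-y)\le y^2/2+y^3/6+Cy^4$. Together with \eqref{eq:moments}, this gives
\begin{equation}\label{eq:cost}
  \E V_\tau+\E\int_0^1\!\!\int_{\Omega^+}\sum_cz_c\ent(u_c)
  \le-\frac12\tr\big(T-\log(1+T)\big)+Cz^2\ell R^3 .
\end{equation}
The shell $\Omega^+\setminus\Omega$ contributes at most $CzR^2r$, which is included
in the error.

The nonzero spectrum of $T$ is that of the operator $A$ on $L^2(\Omega)$ with
kernel $\kappa^2v(x-y)/4\pi$. Put $\psi(b)=-b-\log(1-b)$. Young's inequality
$a-\log(1+a)\ge ab-\psi(b)$, applied in the eigenbases of two operators, gives
\[
  \tr\big(A-\log(1+A)\big)\ge\tr AB-\tr\psi(B),\qquad
  B=\1_\Omega\frac{\kappa^2}{\kappa^2-\Delta}\1_\Omega .
\]
The kernel of $B$ is $\kappa^2e^{-\kappa|x-y|}/(4\pi|x-y|)$, so
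\[
  \tr AB\ge R^3\Big(\frac{\kappa^3}{4\pi}-C\kappa^4\ell\Big)-CR^2\kappa^2 .
\]
Since $\psi$ is convex, Jensen's inequality gives
\[
  \tr\psi(B)\le R^3\int\psi\Big(\frac{\kappa^2}{\kappa^2+p^2}\Big)
  \frac{\dd p}{(2\pi)^3}=R^3\frac{\kappa^3}{12\pi}.
\]
Hence the right side of \eqref{eq:cost} is at most
$R^3(-\kappa^3/12\pi+z^2\ell^C)$.

\smallskip
\noindent\emph{Step 4: hard cores.}
With each virtual particle $x_i$ we create an \emph{actual} particle $x_i'$ of the
same type. Call a point free if it is at distance at least $2\ell$ from all
existing actual particles. If $x_i$ is free, we set $x_i'=x_i$. Otherwise we
choose $x_i'$ uniformly among the free points of $B(x_i,r)$, and say that $i$ is
moved. By (ii), the non-free part of this ball has volume at most
$C\ell^4\ll r^3$. The actual particles are therefore born with an intensity
$z_cu_c'$, where $u_c'\le5$. Also $u_c'=u_c$ except within distance $2r$ of an
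existing actual particle.

Let $\nu$ be the law of the final actual configuration. Girsanov's formula for
point processes and Jensen's inequality (see \cite{BDM}) give
\[
  \cH(\nu,\Pi)\le\E\int_0^1\!\!\int_{\Omega^+}\sum_cz_c\ent(u_c')
  \le\E\int_0^1\!\!\int_{\Omega^+}\sum_cz_c\ent(u_c)+Cz^2r^3R^3 .
\]

The number $n'$ of moved particles satisfies $\E n'\le Cz^2\ell^3R^3$. Write
\[
  \sum_iq_i(f_{x_i'}-f_{x_i})=-\dv F,\qquad
  F=\sum_iq_i(x_i'-x_i)\int_0^1f_{x_i+s(x_i'-x_i)}\dd s .
\]
By (ii), at most $C\ell$ terms of $F$ are nonzero at any point. So
$\|F\|_{L^2}^2\le\ell^Cn'$. If there is no failure, the energy $\cW$ of the actual
configuration satisfies
\[
  \cW-V_1=\sum_iq_i\big(\Phi_1(x_i')-\Phi_1(x_i)\big)+\tfrac12\|\dv F\|^2
  \le\ell^Cn',
\]
by (i) and \eqref{eq:div}. On failure, both $\cW$ and $V_\tau$ are $O(R^C)$.
Combining these estimates with Step~3, we obtain
\begin{equation}\label{eq:onecube}
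  \cH(\nu,\Pi)+\E_\nu\cW\le R^3\Big(-\frac{\kappa^3}{12\pi}+z^2\ell^C\Big).
\end{equation}

\smallskip
\noindent\emph{Step 5: independent cubes.}
The mean smeared charge under $\nu$ is
\[
  \bar n=\E\sum_iq_if_{x_i}-\dv\E F .
\]
The first term equals $-\chi\int_\Omega f_y\,\E\int_0^\tau\Phi_t(y)\dd t\dd y$,
which is negligible in supremum norm. By the Poisson domination,
$|\E F|\le z\ell^C$ pointwise.

We make the mean total charge exactly zero by mixing $\nu$, with negligible
weight, with the law of one ion of suitable sign placed uniformly in $\Omega$.
By convexity, \eqref{eq:onecube} still holds. The negligible part of $\bar n$ now
has integral zero. By the Poincar\'e inequality, it is the divergence of a
negligible $L^2$ field supported in $\Omega^+$. Thus $\bar n=-\dv\bar F$, where
$\bar F$ is supported in $\Omega^+$ and $\|\bar F\|_{L^2}^2\le z^2\ell^CR^3$.

Fill $\Lambda$, up to a boundary layer, with disjoint translates of $\Omega^+$.
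Place an independent copy of $\nu$ in each of them. The hard-core condition holds.
By \eqref{eq:div}, the expected energy between different cubes is
\[
  \sum_{a<b}\langle\bar n_a,\bar n_b\rangle\le\frac12\Big\|\sum_a\bar n_a\Big\|^2
  \le2\pi\beta\sum_a\|\bar F_a\|_{L^2}^2 .
\]
The claim follows from \eqref{eq:onecube} and the classical Gibbs variational
principle.
\end{proof}

\section{Quantum model: decomposition into clusters}\label{sec:quantum}

\subsection{Stability and the one-cluster Hamiltonian}

Removing the long-range part of the Coulomb energy does not destroy stability.

\begin{lemma}\label{lem:stability}
There are $\theta,c_1>0$, independent of $\delta$, such that for large $\beta$ and
all $N$,
\[
  H_N-\mu\cdot N-\frac1{2\beta}\|f_\omega\|^2\ge\theta K+2c_1|N| .
\]
Here $\omega$ is the configuration of all $|N|$ particles.
\end{lemma}

The proof is given in Appendix~\ref{app:stability}. We fix an integer
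$n_0\ge4\eps_*/c_1$. Then $|N_c|\le n_0$ for all $c\in\cC$.

Let $C_0$ be a constant to be chosen in Lemma~\ref{lem:clusters}. For
$1\le|N|\le n_0$ define
\[
  h_N=H_N-\mu\cdot N-C_0\ell^{-2}\1_{\diam\omega\ge3\ell}
  \quad\text{on }\{X_\omega\in\Lambda,\ \diam\omega<8n_0\ell\}.
\]
For $|N|>n_0$ define
\[
  h_N=H_N-\mu\cdot N-\frac1{2\beta}\|f_\omega\|^2-C_0\ell^{-2}|N|
\]
on the configurations in $\Lambda$ that are connected by steps shorter than
$8\ell$. Both operators carry Dirichlet conditions. Put $h=\bigoplus_{N\ne0}h_N$
and $G=e^{-\beta h}$.

We consider the Fock space over the domain space of $h$, in which a cluster is a
fermion if it contains an odd number of fermions and a boson otherwise. We denote
second quantization on this space by $\mathrm d\Gamma$ and $\Gamma$.

\subsection{The cluster decomposition}

Put $\ell'=24n_0\ell$. A small cluster is \emph{crowded} if the centre of another
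small cluster lies at distance less than $\ell'$ from its own centre. On cluster
configurations $(\omega_a)$ define
\[
  U=\frac12\Big\|\sum_af_{\omega_a}\Big\|^2
  -\frac12\sum_{a\text{ small}}\|f_{\omega_a}\|^2
  -C_0\beta\ell^{-2}\#\{\text{crowded clusters}\}.
\]

\begin{lemma}\label{lem:clusters}
If $C_0$ is large enough, then $\Xi_\Lambda\le\tr\big(\Gamma(G)e^{-U}\big)$.
\end{lemma}

\begin{proof}
Choose a real $\zeta\in C_c^\infty(B(0,\ell))$ with $\int\zeta^2=1$ and
$\int|\nabla\zeta|^2\le C\ell^{-2}$. Given the positions $x_i$, draw independent
points $y_i$ with densities $\zeta(y_i-x_i)^2$. Join $i$ and $j$ if
$|y_i-y_j|\le5\ell$. For a partition $\cP$ of the particles, let $J_\cP(x)^2$ be
the probability that $\cP$ is the partition into connected components. Then
$\sum_\cP J_\cP^2=1$. On the support of $J_\cP$, different blocks are at least
$3\ell$ apart, and each block is connected by steps of length at most $7\ell$.

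The function $J_\cP$ is the $L^2(\mathrm dy)$ norm of
$\1_\cP(y)\prod_j\zeta(y_j-x_j)$. It is therefore Lipschitz, and
$\sum_\cP|\nabla_iJ_\cP|^2\le C\ell^{-2}$. If no $j$ satisfies
$3\ell\le|x_i-x_j|\le7\ell$, the edges at $i$ are deterministic and locally
constant, so $\nabla_iJ_\cP=0$. The IMS localization error is thus at most
$C\ell^{-2}$ times the number of particles $i$ for which such a $j$ exists.

We count these particles on the support of $J_\cP$. If $i$ lies in a large block,
we charge its error to that block. If $i$ lies in a small block, there are three
cases.
\begin{itemize}
\item If $j$ lies in the same block, that block has diameter at least $3\ell$.
\item If $j$ lies in another small block, the block of $i$ is crowded.
\item If $j$ lies in a large block, we charge the error to $j$. Since blocks are
$3\ell$ apart, each $j$ is charged at most $Cn_0$ times.
\end{itemize}
So the localization error is covered by the $C_0$-terms in $h$ and $U$. By
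Newton's theorem, $\beta$ times the interaction between different blocks equals
$\sum_{a<b}\langle f_{\omega_a},f_{\omega_b}\rangle$.

Partitions whose blocks have the same compositions are related by permutations.
The corresponding functions $J_\cP\Psi$ are therefore determined by one of them,
which has the symmetry of a vector in the cluster Fock space. Multiplying it by
the square root of the number of such partitions, we obtain an isometry
$\mathcal J$ from the physical Fock space into the cluster Fock space. We have
shown that, as quadratic forms,
\[
  \beta(H_\Lambda-\mu\cdot N)\ge
  \mathcal J^*\big(\beta\,\mathrm d\Gamma(h)+U\big)\mathcal J .
\]
For fixed total particle numbers, $U$ is bounded. The min--max principle and the
Golden--Thompson inequality in each such sector give the claim.
\end{proof}

\subsection{One-cluster traces}

For $|N|\le n_0$ we have $h_N=-\Delta_X/2M+h_N^{\rel}$, where $M$ is the total
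mass. The Dirichlet heat kernel is dominated by the free one. Hence the diagonal
of $G$ on small clusters is a measure $\lambda_0$ satisfying
\[
  \lambda_0\le\lambda:=\1_\Lambda(X)\dd X\otimes\lambda',\qquad
  \lambda'=\sum_{1\le|N|\le n_0}\Big(\frac M{2\pi\beta}\Big)^{3/2}
  e^{-\beta h_N^{\rel}}(y,y)\dd y .
\]

\begin{lemma}\label{lem:traces}
For $L\ge\ell'$ we have $\|G\|\le z$ and
$\sum_{|N|>n_0}\tr e^{-\beta h_N}\le L^3e^{-2\beta\eps_*}$. Moreover,
\[
  z_\lambda\le\sum_{c\in\cC}\rho_c+O(e^{-\beta\eps})\le z,\qquad
  e^{-C\beta}\le\kappa_\lambda^3\le\kappa^3+O(e^{-\beta\eps}).
\]
\end{lemma}

\begin{proof}
Let $|N|=n>n_0$. Lemma~\ref{lem:stability} gives $h_N\ge\theta K+c_1n$. Impose
Neumann conditions on a grid of cubes of side $8\ell$. A connected configuration
occupies a set of at most $n$ cubes that is connected through faces, edges or
corners. There are at most $C^nL^3$ such sets. For each of them, the one-particle
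operator $k$ given by $e^{-\beta\theta K}$, summed over the species, satisfies
$0\le k\le1$ and $\tr k\le Cn\ell^3$. For either statistics, the $n$-particle
trace is at most $t^{-n}\det(1-tk)^{-1}$. With $t=\ell^{-3}$ this is at most
$(C\ell^3)^n$. Therefore
\[
  \sum_{|N|>n_0}\tr e^{-\beta h_N}\le L^3\sum_{n>n_0}(C\ell^3e^{-\beta c_1})^n
  \le L^3e^{-\beta c_1n_0/2}\le L^3e^{-2\beta\eps_*}.
\]

Now let $|N|\le n_0$, and let $Q$ project onto the complexes of composition $N$.
There is $\eta>0$ such that $H_N^{\rel}-\mu\cdot N\ge\eps+2\eta$ on the range of
$1-Q$, for large $\beta$. Put $I=C_0\ell^{-2}\1_{\diam\omega\ge3\ell}$. By the
exponential decay of the complexes,
\[
  I\le2QIQ+2(1-Q)I(1-Q)\le e^{-\ell/C}Q+2C_0\ell^{-2}(1-Q).
\]
By the min--max principle, the first $\operatorname{rank}Q$ eigenvalues of
$h_N^{\rel}$ are bounded below by the numbers $E_c-\mu\cdot N-e^{-\ell/C}$. All
the others are at least $\eps+\eta$. Since
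$H_N^{\rel}\ge\frac12K^{\rel}-C$, we have $\tr e^{-h_N^{\rel}}\le C\ell^{3n_0}$.
The other eigenvalues therefore contribute at most
$C\ell^{3n_0}e^{-\beta(\eps+\eta)}\le Ce^{-\beta\eps}$ to
$\tr e^{-\beta h_N^{\rel}}$. This proves the upper bounds on $z_\lambda$ and
$\kappa_\lambda$.

The lower bound on $\kappa_\lambda$ comes from single electrons. Finally, the
estimates above show that $h\ge\eps_*-o(1)$, so $\|G\|\le z$.
\end{proof}

\section{Quantum-to-classical comparison of the pressure}\label{sec:pressure}

\subsection{Pressure upper bound}

\begin{proposition}\label{prop:Pupper}
We have $\beta P\le\sum_{c\in\cC}\rho_c+\kappa^3/12\pi+O(e^{-\beta\eps})$.
\end{proposition}

\begin{proof}
We dominate $e^{-U}$ by an average of products over the clusters. Consider the
eight grids of cubes of side $2\ell'$ obtained by the shifts in $\{0,\ell'\}^3$.
Two points at distance less than $\ell'$ lie in a common cube of one of these
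grids. Give every cube $D$ of every grid an independent uniform sign $\xi_D$, and
put
\[
  \Theta(X)=\prod_{D\ni X}\big(1+\tfrac12\xi_D\big).
\]
For $n\ge2$ we have $\E_\xi(1+\xi_D/2)^n\ge(5/4)^{n/2}$, and for $n\le1$ this
expectation is $1$. Hence
\[
  \E_\xi\prod_{a\text{ small}}\Theta(X_{\omega_a})
  \ge(5/4)^{\#\{\text{crowded clusters}\}/2}.
\]
Define
\[
  m(\omega)=
  \begin{cases}
  \Theta(X_\omega)\,e^{\ii\phi(f_\omega)+\|f_\omega\|^2/2},&\omega\text{ small},\\
  e^{\ii\phi(f_\omega)},&\omega\text{ large}.
  \end{cases}
\]
Then $|m|\le C$. Since $\beta\ell^{-2}\to0$, we have
$e^{-U}\le\E\,\E_\xi\prod_am(\omega_a)$.

The trace $\tr(\Gamma(G)\Gamma(m))$ is the product of $\det(1-Gm)^{-1}$ over
bosonic clusters and $\det(1+Gm)$ over fermionic clusters. As $\|Gm\|\le Cz$,
\[
  \log\big|\tr(\Gamma(G)\Gamma(m))\big|\le\operatorname{Re}\tr(Gm)+C\tr G^2 .
\]
Lemmas~\ref{lem:clusters} and \ref{lem:traces} now give
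\[
  \Xi_\Lambda\le e^{Cz^2L^3}\,\E\,\E_\xi\exp\int\Theta(X_\omega)\,c_\omega\dd\lambda_0 .
\]

Fix $\phi$, and split $\int(\Theta-1)c_\omega\dd\lambda_0$ according to the cell of
the grid $\ell'\mathbb Z^3$ that contains $X_\omega$. Each term has mean zero under
$\E_\xi$ and is bounded by $Cz\ell^3$. Cells whose indices agree modulo $2$ give
independent terms. H\"older's inequality over these eight classes and Hoeffding's
lemma yield
\[
  \E_\xi\exp\int\Theta\,c_\omega\dd\lambda_0
  \le e^{Cz^2\ell^3L^3}\exp\int c_\omega\dd\lambda_0 .
\]
All the moments $\E\prod_ac_{\omega_a}$ are nonnegative. Expanding the exponential,
we may therefore replace $\lambda_0$ by $\lambda$ under $\E$. The claim follows
from Proposition~\ref{prop:upper} and Lemma~\ref{lem:traces}.
\end{proof}

\subsection{Pressure lower bound}

We use the Berezin--Lieb inequality for the relative entropy
\cite[Lemma~B.1]{Liang}, which follows from monotonicity under channels
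\cite{Lin}. It states that for a continuous family of unit vectors $n_x$ and
probability measures $\nu,\nu'$,
\begin{equation}\label{eq:BL}
  \cH\Big(\int\proj{n_x}\dd\nu,\int\proj{n_x}\dd\nu'\Big)\le\cH(\nu,\nu').
\end{equation}
By homogeneity, $\nu'$ may be any finite positive measure.

\begin{proposition}\label{prop:Plower}
We have $\beta P\ge\sum_{c\in\cC}\rho_c+\kappa^3/12\pi-O(e^{-\beta\eps})$.
\end{proposition}

\begin{proof}
\emph{Step 1: localized complexes.}
Restrict $H_N^{\rel}$ by Dirichlet conditions to the set where all particles lie
within $\ell/10$ of the centre of mass. By exponential decay and the min--max
principle, its lowest eigenvalues $\tilde E_c$, with $N_c=N$, satisfy
$0\le\tilde E_c-E_c\le e^{-\ell/C}$. They are separated by a gap from the rest of
the spectrum. Let $\psi_c$ be corresponding orthonormal eigenfunctions. They form
complete eigenspaces, and each eigenspace is rotation invariant.

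Let $g_c^0$ be the Gaussian in \eqref{eq:packets} for the mass $M_c$. Let $g_c$ be
a normalized smooth radial truncation of it, supported in $|x|\le\ell/10$, with
$\|g_c-g_c^0\|_{L^1}+\|g_c-g_c^0\|_{H^1}\le e^{-\ell}$. Put
\[
  b_c(p)=\Big|\int g_ce^{-\ii p\cdot x}\dd x\Big|^2,\qquad
  b_c^0(p)=\Big(\frac{2\pi\beta}{M_c}\Big)^{3/2}e^{-\beta p^2/2M_c}.
\]
Both are probability densities with respect to $\mathrm dp/(2\pi)^3$, and
$b_c\le b_c^0+e^{-\ell/2}$. Treating $|p|\le\beta$ and $|p|>\beta$ separately, we
find
\[
  0\le\int b_c\log\frac{b_c}{b_c^0}
  \le\int b_c\log\Big(1+\frac{e^{-\ell/2}}{b_c^0}\Big)\le e^{-\beta^2}.
\]
Define activities $\tilde\rho_c$ by
\[
  \log\tilde\rho_c=-\beta(\tilde E_c-\mu\cdot N_c)
  -\int b_c\Big(\frac{\beta p^2}{2M_c}+\log b_c\Big)\frac{\dd p}{(2\pi)^3}.
\]
Then $\tilde\rho_c=\rho_c(1+O(e^{-\beta^2}))$.

\smallskip
\noindent\emph{Step 2: the upper symbol.}
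Consider the Fock space over $\bigoplus_{c\in\cC}L^2(\R^3)$, with each complex
given its own statistics. For a configuration $\bx=((c_i,x_i))_{i\le n}$ in
$\Lambda'=(\ell,L-\ell)^3$, let
\[
  \Psi_\bx=\prod_ia_{c_i}^\dagger\big(g_{c_i}(\cdot-x_i)\big)|0\rangle .
\]
Write $\mathrm d\bx$ for the measure
$\sum_n\frac1{n!}\sum_{c_1,\dots,c_n}\mathrm dx_1\cdots\mathrm dx_n$, and let
$b=\bigoplus_cb_c(-\ii\nabla)$. Then
\begin{equation}\label{eq:symbol}
  \int\proj{\Psi_\bx}\dd\bx
  =\Gamma\Big(\bigoplus_c\int_{\Lambda'}\proj{g_c(\cdot-x)}\dd x\Big)\le\Gamma(b).
\end{equation}

Let $\nu$ be the Gibbs measure of the hard-sphere gas $\Xi^{\cl}_{\Lambda'}$ with
activities $\tilde\rho_c$. Our trial state is
\[
  \widetilde\Gamma=\int\proj{\Psi_\bx}\dd\nu(\bx).
\]
On the support of $\nu$, the number $n$ is at most some $n_L$. The wave packets
are disjoint there, so $\|\Psi_\bx\|=1$.

Apply \eqref{eq:BL} to the vectors $\Psi_\bx/\|\Psi_\bx\|$, with
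$\mathrm d\nu'=\|\Psi_\bx\|^2\1_{n\le n_L}\dd\bx$. By \eqref{eq:symbol} and the
operator monotonicity of the logarithm, the von Neumann entropy satisfies
\begin{align}
  S(\widetilde\Gamma)
  &\ge-\int\log\frac{\mathrm d\nu}{\mathrm d\bx}\dd\nu
  -\tr\big(\widetilde\Gamma\,\mathrm d\Gamma(\log b)\big)\notag\\
  &=-\int\log\frac{\mathrm d\nu}{\mathrm d\bx}\dd\nu
  -\E_\nu\sum_i\int b_{c_i}\log b_{c_i}\frac{\dd p}{(2\pi)^3}.
  \label{eq:entropy}
\end{align}

\smallskip
\noindent\emph{Step 3: return to electrons and nuclei.}
For $\bx$ in the support of $\nu$, let $\Psi'_\bx$ be the normalized,
(anti)symmetrized product of the wave functions
$g_{c_i}(X-x_i)\psi_{c_i}(y)$. It satisfies the Dirichlet conditions on $\Lambda$.
On its support, two particles belong to the same factor exactly when they are
within distance $\ell$. In $\langle\Psi'_\bx,\Psi'_{\bx'}\rangle$, therefore, only
permutations that map complexes to complexes contribute. This gives
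$\langle\Psi'_\bx,\Psi'_{\bx'}\rangle=\langle\Psi_\bx,\Psi_{\bx'}\rangle$. Hence
the physical state $\widetilde\Gamma'=\int\proj{\Psi'_\bx}\dd\nu$ has the same
entropy as $\widetilde\Gamma$.

The energy of $\Psi'_\bx$ is the sum of the energies of its factors plus the
Coulomb interaction of their mean charge densities. Under $\nu$, conditionally on
the positions and the eigenspaces, the labels $c_i$ are independent and uniform
within each eigenspace. After averaging over the labels, each charge density is
radial. Newton's theorem gives
\[
  \beta\tr\big((H_\Lambda-\mu\cdot N)\widetilde\Gamma'\big)
  =\E_\nu\Big[\cW+\beta\sum_i\Big(\tilde E_{c_i}-\mu\cdot N_{c_i}
  +\int\frac{b_{c_i}p^2}{2M_{c_i}}\frac{\dd p}{(2\pi)^3}\Big)\Big].
\]
Together with \eqref{eq:entropy} and the quantum Gibbs variational principle, this
yields
\[
  \log\Xi_\Lambda\ge-\int\log\frac{\mathrm d\nu}{\mathrm d\bx}\dd\nu
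  +\E_\nu\Big[\sum_i\log\tilde\rho_{c_i}-\cW\Big]=\log\Xi^{\cl}_{\Lambda'} .
\]

Finally, lower the activities of the ions of one sign by a common factor until
the mixture is exactly neutral. This decreases $\Xi^{\cl}_{\Lambda'}$. By
Assumption~\ref{ass}, it changes the total activity and $\kappa^3$ by
$O(e^{-\beta\eps})$. Proposition~\ref{prop:lower} completes the proof.
\end{proof}

Propositions~\ref{prop:Pupper} and \ref{prop:Plower} prove
Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:H}]
For one electron with one proton, $E(N)-E_H|N|=|E_H|$. For every other $N\ne0$,
\eqref{eq:F} gives
\[
  E(N)-E_H|N|\ge|E_H|+(|E_H|-B)(|N|-1).
\]
Thus $\mu^*\in\cR$ and $\eps_*=|E_H|$. This value is attained by the electron and
by the proton, so Remark~\ref{rem:neutral} applies. This proves the first
assertion.

Only finitely many $N$ satisfy $E(N)-E_H|N|\le2|E_H|$, and the excited levels of
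the atom have $E_c-2E_H\ge\frac74|E_H|$. Under the additional hypothesis we can
therefore choose $\eps>\frac32|E_H|$ such that $\cC$ consists of the spin states
of the electron, the proton and the ground-state atom. Neutrality makes the
electron and proton densities equal to $\rho_0$. Hence
$\kappa^2=8\pi\beta\rho_0$ and $\kappa^3=e^{-\frac32\beta|E_H|+o(\beta)}$. The
second assertion follows from \eqref{eq:main}.
\end{proof}

\appendix

\section{Stability without the long-range repulsion}\label{app:stability}

We use the stability of matter with Yukawa potentials \cite[Appendix]{CLY88}:
there is $C$ such that
\begin{equation}\label{eq:Yukawa}
  K+\alpha W[e^{-|x|}/|x|]\ge-C|N|\qquad\text{for all }N\text{ and }0\le\alpha\le4 .
\end{equation}
The argument is a variant of the sliding method of \cite{CLY88,CLY89}, averaged
over many scales.

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
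Let $c_0>0$ satisfy $E(N)\ge\mu^*\cdot N+c_0|N|$ for all $N$, and let
$0<\theta<1/4$. Choose a real $\vartheta\in C_c^\infty(\R^3)$ with
$\sum_{a\in\mathbb Z^3}\vartheta(x-a)^2=1$ and $\int\vartheta^4\ge1-\theta$. For an
integer $n$, set
\[
  j(x)=\int\vartheta(y)^2\vartheta(x+y)^2\dd y,\qquad
  \bar j(x)=\frac1n\sum_{k=n+1}^{2n}j(2^{-k}x).
\]
Localize each particle with this partition of unity on the scale $2^k$, and apply
the bound on $E(N)$ to the particles of each cell. Averaging over the translations
of the grid and over $k$, we obtain from the IMS formula
\begin{equation}\label{eq:sliding}
  K+W[\bar j/|x|]\ge\mu^*\cdot N+(c_0-C_\theta4^{-n})|N| .
\end{equation}

Put $b=(1-\theta)j(0)$, so that $\theta\le1-b\le2\theta$, and define
\[
  u(x)=\frac{1-(1-\theta)\bar j(x)-(1-b)e^{-|x|}}{|x|}-v(x).
\]
This function is continuous, with $u(0)=1-b-v(0)$. We show that $\widehat u\ge0$.

Write the Fourier transform of $j/|x|$ as $4\pi j(0)F(p)/p^2$. Since $\widehat j$
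is an even nonnegative Schwartz function, we have $0\le F\le C_\theta p^2$ and
$|F-1|\le C_\theta p^{-2}$. With $\bar F(p)=\frac1n\sum_kF(2^kp)$,
\[
  \frac{p^2}{4\pi}\widehat u(p)
  =b\big(1-\bar F(p)\big)+\frac{1-b}{1+p^2}-|\widehat\sigma(\ell p)|^2 .
\]
Summation over the dyadic scales gives
$\bar F-1\le C_\theta\min\{1/n,\,4^{-n}p^{-2}\}$. We fix $n$ so large that this is
at most $\frac\theta2(1+p^2)^{-1}$, and that $C_\theta4^{-n}\le\theta$ in
\eqref{eq:sliding}. Then
\[
  \frac{p^2}{4\pi}\widehat u(p)\ge
  \max\Big\{\frac{\theta}{2(1+p^2)},\ 1-C_{\theta,n}p^2\Big\}
  -|\widehat\sigma(\ell p)|^2 .
\]
We have $1-|\widehat\sigma(p)|^2\ge\min\{p^2,1\}/C$ and
$|\widehat\sigma(p)|^2\le Cp^{-2}$. For large $\ell$, the first bound gives
$\widehat u\ge0$ in a fixed neighbourhood of the origin, and the second gives it
elsewhere. Hence $W[u]\ge-\frac12u(0)\sum_ie_i^2$.

Since $\frac1{2\beta}\|f_\omega\|^2=W[v]+\frac12v(0)\sum_ie_i^2$, it follows that
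\begin{align*}
  H_N-\frac1{2\beta}\|f_\omega\|^2\ge{}&
  \frac\theta2K+(1-\theta)\big(K+W[\bar j/|x|]\big)\\
  &+\frac\theta2\Big(K+\frac{2(1-b)}\theta W[e^{-|x|}/|x|]\Big)
  -\frac{1-b}2\sum_ie_i^2 .
\end{align*}
By \eqref{eq:Yukawa} and \eqref{eq:sliding}, the right side is at least
$\frac\theta2K+\mu^*\cdot N+(c_0-C\theta)|N|$, with $C$ independent of $\theta$.
Choose $\theta$ small, use $\mu\to\mu^*$, and rename $\theta/2$ as $\theta$.
\end{proof}

\end{document}
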